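\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\wt}{\widetilde}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Uniform rectifiability and the corona problem]{Uniform rectifiability, $\eps$-approximation, and the corona problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

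\begin{abstract}
Let $\Omega$ be a plane domain whose boundary is contained in a uniformly rectifiable set. By a theorem of Hofmann, Martell and Mayboroda, bounded analytic functions in $\Omega$ are $\eps$-approximable off that set, which is the geometric half of Carleson's proof of the corona theorem. We show that the corona theorem may nevertheless fail in $\Omega$. We also show that it holds if $\partial\Omega$ is itself uniformly rectifiable and harmonic measure is quantitatively absolutely continuous.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper settles the corona problem for plane domains whose boundary lies on an Ahlfors regular curve. Carleson \cite{C1} proved the corona theorem in the disc. For infinitely connected domains, a long line of work has treated boundaries contained in a curve: homogeneous subsets of the line \cite{C2}, arbitrary subsets of the line \cite{GJ} and of $C^{1+\alpha}$ curves \cite{Mo}, and homogeneous subsets of Lipschitz graphs \cite{N}. The natural end of this line is the class of Ahlfors regular curves. These are the curves on which the Cauchy integral is $L^2$ bounded \cite{Da}, and their regular subsets are the uniformly rectifiable subsets of the plane \cite{DS}. We show that the corona theorem is false in this class, and that it is restored by quantitative control of harmonic measure.

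To see why the question is natural, recall that in the disc one has the following facts (see \cite[Ch. VIII]{G1}).
\begin{enumerate}
\item[$(i)$] Bounded analytic functions are $\eps$-approximable for every $\eps>0$.
\item[$(ii)$] If $|\theta|\,dA$ is a Carleson measure, then $\dbar u=\theta$ has a solution which is bounded on the boundary.
\item[$(iii)$] The corona theorem holds.
\end{enumerate}
Item $(iii)$ follows from $(i)$ and $(ii)$ by algebra. Hofmann, Martell and Mayboroda \cite{HMM} discovered that $(i)$ requires no connectivity at all. It holds in the complement of any uniformly rectifiable set, even though harmonic measure may then be singular \cite{BJ}, because such a set is approximated by Lipschitz graphs outside a family of cubes satisfying a Carleson packing condition. One may therefore hope that $(iii)$ also survives in that generality.

Our two results are as follows; the terms are defined below.

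\begin{theorem}\label{t1}
There exist a continuum $\Gamma\subset\C$ with
\begin{equation}\label{reg}
H^1\big(\Gamma\cap B(x,r)\big)\le Cr,\qquad x\in\C,\ r>0,
\end{equation}
a domain $\Omega\subset\Ch$ with $\partial\Omega\subset\Gamma$, and functions $f_1,f_2\in H^\infty(\Omega)$ with $\max(|f_1|,|f_2|)\ge 1/10$, such that $f_1g_1+f_2g_2=1$ has no solution in $H^\infty(\Omega)$. The set $\partial\Omega$ consists of one point and a sequence of disjoint analytic Jordan curves shrinking to it.
\end{theorem}

\begin{theorem}\label{t2}
Let $\Omega\subset\Ch$ be a domain containing $\infty$ whose boundary is UR. Suppose that $(D_p)$ holds in $\Omega$ for some $p<\infty$. Then the corona theorem holds in $\Omega$. The bounds for the solutions depend only on the number of data, their upper and lower bounds, $p$, and the UR and $(D_p)$ constants.
\end{theorem}

\begin{definition}({\bf Corona theorem}).
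The corona theorem holds in $\Omega$ if, whenever $f_1,\dots,f_m\in H^\infty(\Omega)$ and $\inf_\Omega\max_j|f_j|>0$, there are $g_j\in H^\infty(\Omega)$ with $\sum f_jg_j=1$.
\end{definition}

\begin{definition}({\bf ADR and UR}).
A compact set $E\subset\C$ is Ahlfors--David regular (ADR) if $H^1(E\cap B(x,r))\approx r$ for $x\in E$ and $0<r<\diam E$. It is uniformly rectifiable (UR) if, in addition, it is contained in a continuum satisfying \eqref{reg}. Such a continuum is itself UR, and lies on an Ahlfors regular curve \cite{DS}.
\end{definition}

Given $E$, we write $\delta(z):=\dist(z,E)$ and $\sigma:=H^1|_E$. A measure $\mu\ge0$ is a Carleson measure if $\mu(B(x,r))\le Cr$ for $x\in E$ and $r>0$.

\begin{definition}({\bf $\eps$-approximability}).
A bounded function $f$ in $\C\setminus E$ is $\eps$-approximable if there is $\vp$ with $\|f-\vp\|_\infty<\eps$ such that $|\nabla\vp|\,dA$ is a Carleson measure.
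\end{definition}

\begin{definition}({\bf Property $(D_p)$}).
Let $E=\partial\Omega$, and let $Nu(x)$ be the supremum of $|u(z)|$ over $z\in\Omega$ with $|z-x|\le2\delta(z)$. We say that $(D_p)$ holds if the solution $u_\phi$ of the Dirichlet problem with data $\phi\in C(E)$ satisfies $\|Nu_\phi\|_{L^p(\sigma)}\le C\|\phi\|_{L^p(\sigma)}$.
\end{definition}

Property $(D_p)$ expresses the weak-$A_\infty$ property of harmonic measure; see \cite{BL,HL}, and \cite{AHMMT} for its geometric meaning. By Lavrentiev's theorem, the maximum principle, and the criterion of \cite{BL}, it holds for example when $E$ is an ADR subset of a chord-arc curve. Thus Theorem \ref{t2} extends the results of \cite{C2} and \cite{N}, and imposes no shape on the curve. In Theorem \ref{t1}, harmonic measure and arclength are mutually absolutely continuous, so qualitative absolute continuity is no substitute for $(D_p)$.

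Let us compare Theorem \ref{t1} with earlier work. The counterexamples to the corona theorem that we know in the literature on Riemann surfaces are not planar; they are due to Cole (see \cite{Ga2}) and to Barrett and Diller \cite{BD}. Further positive results in the plane appear in \cite{Be,JM,Ha,EG}. The point of Theorem \ref{t1} is the position of the boundary. Gamelin \cite{Ga1} showed how to join finitely connected domains with growing corona constants into a single domain, and by shrinking the pieces one can always make the total length finite. Shrinking is of no help with \eqref{reg}, which is scale invariant and has to hold in every piece with the same constant.

We start from a cuspidal variant of Cole's example, in which the obstruction is carried by a differential with a pole of high order at infinity. We then remove that pole, one order at a time, at negligible cost. The tools are a branching of positive point masses in the manner of a Riesz product, Runge's theorem, and Hilbert's lemniscate theorem. Each step adds only curves obeying a Carleson packing condition, and this gives \eqref{reg}. For Theorem \ref{t2}, we combine \cite{HMM} with the classical duality argument for $(ii)$.

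Two intermediate questions are not answered here: whether $(D_p)$ can be dropped from Theorem \ref{t2}, and whether the corona theorem holds for arbitrary subsets of an arbitrary Lipschitz graph (cf. \cite[Ch. 9]{HaL}). The boundary in Theorem \ref{t1} is not lower regular, and our construction uses closed curves in an essential way.

\subsection{Further notation and definitions}

\begin{itemize}
\item $\B_R$ is the closed disc $\{|z|\le R\}$. The radius of a disc $D$ is $r(D)$, and $2D$ is its concentric double.
\item A \emph{differential} is a form $\omega=A(z)\,dz$ with $A$ rational. We write $|\omega|:=|A||dz|$. It is \emph{holomorphic at $\infty$} if $A=O(z^{-2})$, and in that case $\int_{|z|=R}|\omega|\to0$ as $R\to\infty$.
\item A curve is \emph{nearly round}, with center $c$, if it is analytic and has the form $c+\rho e^{h(t)+it}$, with $h$ real and $|h|+|h'|<1/10$.
\item $C$ denotes a constant which may change from line to line, and $C_j$ one that depends only on $j$.
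\end{itemize}

\section{Trees of discs and extensions}\label{s2}

We first set up the language in which the geometry and the analysis will be tracked together.

\begin{definition}\label{dtree}
A \emph{tree} is a family of closed discs, any two of which are nested or disjoint, with a largest element, the \emph{root}. Each disc $D$ has a \emph{frame} $L_D$, consisting of $\partial D$, the horizontal diameter of $D$, and at most one nearly round curve, concentric with $D$ and interior to it. The children $D'$ of $D$ must satisfy:
\begin{enumerate}
\item[$(a)$] the discs $2D'$ are pairwise disjoint and contained in $D$;
\item[$(b)$] $\sum r(D')\le r(D)/2$;
\item[$(c)$] each $D'$ meets $L_D$.
\end{enumerate}
A childless disc either is a \emph{slot}, or carries a \emph{hole}, namely the closed region bounded by the nearly round curve in its frame. The \emph{body} of the tree is $\C$ minus the interiors of the slots and holes.
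\end{definition}

Unless stated otherwise, trees are finite and the root is centered at $0$. We may always enlarge the root, by adding a concentric disc at least twice as large.

\begin{lemma}\label{ltree}
Consider a tree which is finite, or in which the root has a sequence of children converging to a point of its frame, each with finitely many descendants. Then the boundaries of all the holes lie in a continuum satisfying \eqref{reg} with an absolute constant.
\end{lemma}

The proof is given in Appendix \ref{app}.

\begin{definition}\label{dext}
Let $\Phi=(\omega;P_1,\dots,P_k)$, where $\omega$ is a differential, the $P_l$ are non-constant polynomials, and $0\le k\le2$. Suppose that all finite poles of $\omega$ and all zeros of the $P_l$ lie in $\{|z|<R_0\}$. An \emph{extension of $\Phi$ at radius $R_0$, with error $\eps$}, consists of data $\wt\Phi=(\wt\omega;\wt P_1,\dots,\wt P_k)$ of the same kind, a tree with slots $T_i(\B_{R_0})$, where $T_i(z)=c_i+s_iz$ and $s_i>0$, and weights $w_i>0$ with $\sum w_i=1$, such that:
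\begin{enumerate}
\item[$(1)$] for each $i$ and $l$, we have on $\B_{R_0}$
$$\wt P_l\circ T_i=(1+e)P_l,\qquad w_i^{-1}T_i^*\wt\omega=(1+e')\,\omega+e''dz,$$
where $e,e',e''$ are holomorphic and bounded by $\eps$;
\item[$(2)$] on the body, $\wt\omega$ has no poles and the $\wt P_l$ have no zeros.
\end{enumerate}
The \emph{mass} of the extension is $\sum_H\int_{\partial H}|\wt\omega|$, the sum being over its holes.
\end{definition}

\begin{remark}\label{rcomp}
Extensions may be composed. Given an extension $\wt\Phi$ of $\Phi$, extend $\wt\Phi$ at the radius of its root, and put a copy of the first tree in each slot of the second. The result is an extension of $\Phi$. Let the error of the second extension tend to $0$. Then the error of the composite is eventually less than twice the first error. Moreover, since the weights sum to $1$, the total of $\int_{\partial H}|\cdot|$ over the copies of an old hole $H$ tends to its old value, and the values of the polynomials on these copies tend to the old values. Thus masses add, up to an error that we can make as small as we please.
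\end{remark}

\begin{remark}\label{rres}
Let $\rho=\prod P_l^{-a_l}$, with integers $a_l\ge0$, and let $\wt\rho$ be formed in the same way from the $\wt P_l$. Cauchy's theorem on the body and property $(1)$ give
\begin{equation}\label{eres}
|\res_\infty(\wt\rho\,\wt\omega)-\res_\infty(\rho\,\omega)|\le\sum_H\int_{\partial H}|\wt\rho\,\wt\omega|+o(1),
\end{equation}
where $o(1)\to0$ with the error, for fixed $\Phi$, $R_0$ and $\rho$.
\end{remark}

Our main tool is the following.

\begin{proposition}\label{pmain}
Let $\omega$ be a differential, let $P,Q$ be non-constant polynomials, and put $X:=1/P$ and $Y:=1/(PQ)$. Suppose that
\begin{equation}\label{mom}
\res_\infty(X^aY^b\omega)=0\qquad\text{for all integers }a,b\ge0.
\end{equation}
Then for all large $R_0$ and all $\eps>0$, there is an extension $(\wt\omega;\wt P,\wt Q)$ at radius $R_0$, with error and mass at most $\eps$, such that $\wt\omega$ is holomorphic at $\infty$, and such that $\wt X:=1/\wt P$ and $\wt Y:=1/(\wt P\wt Q)$ are bounded by $1/8$ on the body.
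\end{proposition}

\section{Failure of the corona theorem: proof of Theorem \ref{t1}}

In this section we assume Proposition \ref{pmain}, which is proved in Section \ref{s4}.

\smallskip
\noindent{\bf Step 1: the model.} Fix $n\ge2$, and let
$$P=z^n,\qquad Q=z,\qquad \omega=z^{n^2-n-2}\,dz,$$
so that $X=z^{-n}$ and $Y=z^{-n-1}$. The residue in \eqref{mom} is non-zero only if $an+b(n+1)=n^2-n-1$. This forces $b\equiv-1\pmod n$, whence $b(n+1)\ge n^2-1$, which is impossible. Thus \eqref{mom} holds.

Consider the pair $(X-\frac12,Y)$ on $\{|z|\ge1\}$. If $|X-\frac12|\le\frac18$, then $|Y|\ge(3/8)^{3/2}>\frac18$. On the unit circle we have $|X-\frac12|\ge\frac12$, and $\int_{|z|=1}|\omega|=2\pi$. The zeros of $X-\frac12$ are the $n$ roots of $z^n=2$. They are simple, and
\begin{equation}\label{gain}
\sum_{z^n=2}\res_z\frac{\omega}{(X-\frac12)Y}=-\sum_{z^n=2}\frac{z^{n^2+n}}{n}=-2^{n+1}.
\end{equation}

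\smallskip
\noindent{\bf Step 2: finitely connected domains.} Apply Proposition \ref{pmain} to the model, with $\eps$ small depending on $n$ and $R_0$. Give each slot the hole $T_i(\B_1)$, and let $\Omega_n$ be the complement in $\Ch$ of all the holes. Put
$$\omega_n:=\wt\omega,\qquad f^n=(f_1^n,f_2^n):=(\wt X-\tfrac12,\wt Y),\qquad \mathbf a:=f^n(\infty)=(-\tfrac12,0).$$
These are holomorphic on $\overline{\Omega_n}$, including at $\infty$. On the body we have $|f_1^n|\ge3/8$, and in the slots $f^n$ is as close as we please to the model. Hence
$$\tfrac19\le\max(|f^n_1|,|f^n_2|)\le2\ \text{ on }\overline{\Omega_n},\qquad |f^n_1|\ge\tfrac13\ \text{ on }\partial\Omega_n,\qquad\int_{\partial\Omega_n}|\omega_n|\le8 .$$
The zeros of $f_1^n$ in $\Omega_n$ are simple, and there are $n$ of them in each slot. Since $\sum w_i=1$, the sum of the residues of $\omega_n/(f_1^nf_2^n)$ at these zeros is within $1$ of the number in \eqref{gain}.

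By Rouch\'e's theorem and Cauchy's formula, there is $\kappa_n\in(0,10^{-3})$ with the following property. Let $f=(f_1,f_2)$ be holomorphic, with $|f-f^n|\le\kappa_n$, on the part of $\Omega_n$ lying in a disc that contains the root in its interior. Then the zeros of $f_1$ there are simple, and
\begin{equation}\label{gain2}
\Big|\sum_{f_1(z)=0}\res_z\frac{\omega_n}{f_1f_2}\Big|\ge2^n .
\end{equation}

\smallskip
\noindent{\bf Step 3: assembly.} We choose $0<x_n\le x_{n-1}/10$, with $x_1=1$, and small $s_n>0$. Set $B_n:=B(x_n,x_n/4)$, $S_n(z):=(z-x_n)/s_n$, and
$$h_n(z):=\frac z{x_n}\big(f^n(S_nz)-\mathbf a\big),\qquad n\ge2 .$$
Then $h_n(0)=0$. Also $|z-x_n|\,|f^n(S_nz)-\mathbf a|=O(s_n)$ on $S_n^{-1}(\Omega_n)$. So as $s_n\to0$, we have $h_n\to0$ uniformly off $B_n$, and $h_n-(f^n\circ S_n-\mathbf a)\to0$ uniformly on $S_n^{-1}(\Omega_n)$.

Inductively, first take $x_n$ so small that $|h_2+\dots+h_{n-1}|\le\kappa_n/3$ on $B_n$. Then take $s_n$ so small that the rescaled root has radius less than $x_n/100$, that
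$$|h_n|\le2^{-n}\min_{m\le n}\kappa_m/3\ \text{ off }B_n,\qquad |h_n-(f^n\circ S_n-\mathbf a)|\le\kappa_n/3\ \text{ on }S_n^{-1}(\Omega_n),$$
and that $\int_{\partial B_n}|S_n^*\omega_n|\le1$. The last condition can be met because $\omega_n$ is holomorphic at $\infty$.

Let $\Omega$ be the complement in $\Ch$ of $\{0\}$ and of all the rescaled holes, and let $f:=\mathbf a+\sum h_n$. The rescaled roots are the children of $\B_1$ in a tree, so Lemma \ref{ltree} provides $\Gamma$. The function $f$ is holomorphic in $\Omega$. It is within $\kappa_n$ of $f^n\circ S_n$ on $B_n\cap\Omega$, and within $10^{-3}$ of $\mathbf a$ outside all the $B_n$. Thus $f$ is bounded, and $\max(|f_1|,|f_2|)\ge1/10$.

Suppose that $f_1g_1+f_2g_2=1$ with $g_1,g_2\in H^\infty(\Omega)$. Then $g_2=1/f_2$ at the zeros of $f_1$. We apply the residue theorem to $g_2\,S_n^*\omega_n/f_1$ in $B_n\cap\Omega$, integrating over $\partial B_n$ and over curves that shrink to the boundaries of the holes. On these curves $|f_1|\ge1/4$. By \eqref{gain2},
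$$2\pi\,2^n\le4\,(8+1)\,\|g_2\|_\infty\qquad\text{for every }n\ge2,$$
which is absurd. This proves Theorem \ref{t1}. \qed

\begin{remark}
The corona theorem also fails in a domain with ADR boundary. Remove the interiors of the holes from the continuum $\Gamma$ of Appendix \ref{app}; what remains is a continuum $\Gamma'$ satisfying \eqref{reg}. From the middle of each Whitney square $I$ of $\Omega\cap\C$ that meets $\Gamma'$, delete a four-corner Cantor set of size comparable to $I$. Its length is comparable to $H^1(\Gamma'\cap2I)$, so the new boundary is ADR. The deleted sets are removable \cite{G2}, so $H^\infty$ is unchanged. The new boundary is of course not UR.
\end{remark}

\section{Removing the pole at infinity: proof of Proposition \ref{pmain}}\label{s4}

We need two constructions. The first removes the pole of a differential when no polynomials are present. Its gain comes from positivity: one unit of mass serves arbitrarily many generations of slots.

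\begin{lemma}\label{lS}
Let $G$ be a differential with finite poles in $\{|z|<R_0\}$, and let $\eps>0$. There is an extension $\wt G$ at radius $R_0$, with error $\eps$, which is holomorphic at $\infty$ and has mass at most $2\pi|\res_\infty G|+\eps$.
\end{lemma}

\begin{proof}
Let $b:=-\res_\infty G$ be the sum of the finite residues of $G$. Write $G=(A+B)\,dz$, where $B$ is the sum of the finite principal parts, minus $b/(z-10R_0)$. Then $B=O(z^{-2})$, and $A$ is holomorphic in $\{|z|<10R_0\}$. Choose a polynomial $A_0$ with $|A-A_0|<\eps/4$ on $\B_{R_0}$. In the variable $\xi:=z/(100R_0)$, write $A_0\,dz=\sum_{k=0}^da_k\xi^kd\xi$, and fix $c>0$ with $4c\sum|a_k|\le1$.

Let $e_1,\dots,e_M$ be the $M$-th roots of unity, with $M>2d+4$, and put
$$\mu_l:=\frac1M\Big(1-2c\operatorname{Re}\sum_{k=0}^da_ke_l^{k+1}\Big).$$
Then $\mu_l>0$ and $\sum\mu_l=1$. Expanding in powers of $\xi$, we find
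$$\sum_l\frac{\mu_l}{\xi-e_l}=c\sum_{k=0}^da_k\xi^k+O(|\xi|^{M-d-2}),\qquad|\xi|\le\tfrac12,$$
with an absolute implicit constant. Set
$$\Pi:=\sum_l\frac{\mu_l\,d\xi}{\xi-e_l}+c\,B(z)\,dz .$$
Since $c$ does not depend on $M$, we may fix $M$ so large that $c^{-1}\Pi=G+e''dz$ on $\B_{R_0}$, with $e''$ holomorphic and $|e''|<\eps/2$. At infinity, $\Pi=d\xi/\xi+O(\xi^{-2})\,d\xi$.

Start with the differential $dz/z-dz/(z-1)$ and the root $\B_4$, and call the pole at $0$ \emph{active}. To \emph{split} an active pole $\mu\,dz/(z-x)$, replace it by the pull-back of $\mu\Pi$ under $\xi=(z-x)/s$, with $s>0$ small. This creates a slot $\{|\xi|\le1/100\}$ with weight $c\mu$, new active poles at $\xi=e_l$ with total residue $\mu$, and a pole at $\xi=1/10$ whose residue has modulus $c\mu|b|$. The differential remains holomorphic at $\infty$.

As $s\to0$, the change tends to zero uniformly on all earlier slots. The remaining terms of the differential are holomorphic near $x$, so their pull-backs to the new slot tend to zero as well. By splitting one pole at a time, and taking each $s$ small enough, we therefore keep the error below $\eps$ in every slot.

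To the tree we add the disc $\{|\xi|\le2\}$, with the circle $|\xi|=1$ in its frame. Its children are the slot and very small discs centered at the new poles. Each pole lies on the frame of the parent disc, so these small discs may be shrunk at will, and Definition \ref{dtree} is satisfied.

Now split $L$ complete generations of active poles. Each generation has total residue $1$, so the slots have total weight $cL$. The poles outside the slots are simple, and the moduli of their residues add up to $2+cL|b|$. Surround them by tiny round holes, divide the differential and the weights by $cL$, and take $L$ large.
\end{proof}

The second construction supplies a polynomial which is prescribed in the slots and large on the body. Its zeros are arranged along a closed curve around each slot, and the holes that they require are very small.

\begin{lemma}\label{lW}
There is an absolute constant $\theta_0>0$ for which the following holds. Let $P$ be a non-constant polynomial, let $j\ge0$, and let $R\ge10R_0$. Let $\Phi=(G)$ or $\Phi=(G;Q)$, and suppose that the finite poles of $G$ and the zeros of the polynomials lie in $\{|z|<R_0\}$. Consider an extension of $\Phi$ at radius $10R$, with error less than $1$, and with differential $\wt G$. Let $\mathcal O$ be the union of its body and the annuli $T_i(\{R_0\le|z|\le10R\})$. Let $\Lambda$ be bounded, positive and continuous on $\mathcal O$, with
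\begin{equation}\label{hyp}
\Lambda\circ T_i\le\theta_0|P|\qquad\text{for }R_0\le|z|\le10R .
\end{equation}
Then for every $\eps>0$, there are a polynomial $\wt P$ and a new tree, with slots $T_i(\B_{R_0})$ and with body contained in $\mathcal O$, such that:
\begin{enumerate}
\item[$(1)$] $\wt P\circ T_i=(1+e)P$ on $\B_{R_0}$, with $e$ holomorphic and $|e|\le\eps$;
\item[$(2)$] $|\wt P|\ge\Lambda$ on the new body;
\item[$(3)$] the sum of $\int|\wt G\wt P^j|$ over the boundaries of the holes of the new tree is at most
$$\sum_H\big(8\sup_{\partial H}\Lambda\big)^j\int_{\partial H}|\wt G|\;+\;C_j\sum_i\int_{T_i(\{|z|=R\})}\frac{\Lambda^{j+1}\,|\wt G|}{|P\circ T_i^{-1}|}\;+\;\eps,$$
where $H$ runs over the old holes.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K$ be the union of the old holes and the discs $T_i(\B_R)$. It consists of disjoint closed Jordan domains with analytic boundaries. Define $p:=P\circ T_i^{-1}$ near $T_i(\B_R)$, and $p:=2\sup_{\partial H}\Lambda$ near an old hole $H$. Put $P_0:=\prod_iP\circ T_i^{-1}$. Near each component of $K$, the quotient $p/P_0$ is holomorphic and has no zeros, so it has a logarithm. By Runge's theorem, there is a polynomial $q=\sum q_kz^k$ such that $P_0e^q/p$ is as close to $1$ as we wish on a neighborhood $\mathcal N$ of $K$. Replace each factor $e^{q_kz^k}$ with $k\ge1$ and $q_k\neq0$ by $(1+q_kz^k/M_k)^{M_k}$, where the integers $M_k$ increase very rapidly. We obtain a polynomial $V$, with $V/p$ close to $1$ on $\mathcal N$. Its zeros are those of $P_0$, together with finitely many \emph{outer zeros}. The latter lie on circles centered at $0$, with very large and rapidly increasing radii.

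Next we choose a polynomial $U$ such that $\{|U|=1\}$ consists of one analytic Jordan curve around each component of $K$. We require that these curves lie in $\mathcal N$, that they be as $C^1$-close to $\partial K$ as we wish, that $|U|<1$ exactly inside them, and that $U'\ne0$ on them. This is a standard form of Hilbert's lemniscate theorem. Indeed, the Green function $g$ of $\Ch\setminus K$ with pole at $\infty$ continues analytically across $\partial K$, with non-vanishing gradient there. The Fekete polynomials $U_m$ of $K$ satisfy $m^{-1}\log|U_m|\to g+\log\operatorname{cap}K$ locally uniformly off $K$ \cite[\S5.5]{Ra}, and hence with derivatives. One takes $U=U_m/(e^{\gamma}\operatorname{cap}K)^m$, with $\gamma>0$ small and $m$ large.

We now set
$$\wt P:=V\,(1-U^N),$$
and let $N\to\infty$. On compact subsets of $\{|U|<1\}$ we have $\wt P/V\to1$. This gives $(1)$ and, by \eqref{hyp}, it gives $(2)$ on compact subsets of the inside of the curves around the slots. On closed subsets of $\{|U|>1\}$ that avoid the outer zeros, $|\wt P|\to\infty$ uniformly. Three kinds of places remain.

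\smallskip
\noindent{\bf Case 1: the old holes.} Replace $H$ by the component $H'$ of $\{|U|^N\le2\}$ which contains it. Its boundary is $C^1$-close to $\partial H$, so it is nearly round and lies in the same disc of the tree. On $\partial H'$ we have $1\le|1-U^N|\le3$, so $|\wt P|\le8\sup_{\partial H}\Lambda$. Outside $H'$, in a fixed small neighborhood, $|\wt P|\ge|V|\ge\Lambda$. These holes give the first sum in $(3)$, up to a small error.

\smallskip
\noindent{\bf Case 2: the curve $\gamma_i\subset\{|U|=1\}$ around $T_i(\B_R)$.} Near $\gamma_i$, the function $\log U$ is a local conformal coordinate. The zeros $x$ of $1-U^N$ lie on $\gamma_i$, with spacing $(2\pi+o(1))\,d_x$, where $d_x:=1/(N|U'(x)|)$. If $z$ is in a fixed small neighborhood of $\gamma_i$, and $x$ is the nearest zero, then
$$|1-U(z)^N|\gtrsim\min(1,|z-x|/d_x),$$
and the two sides are comparable when $|z-x|\le d_x$. The constants are absolute. By \eqref{hyp}, we have $\Lambda/|V|\le2\theta_0$ there. Put a round hole at $x$, of radius
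$$\rho_x:=C_*\,d_x\,\Lambda(x)/|V(x)| .$$
If $C_*$ is a large absolute constant, $\theta_0$ is small, and $N$ is large, then $|\wt P|\ge\Lambda$ in this neighborhood outside the holes, and $|\wt P|\le C\Lambda$ on their boundaries. These holes contribute at most
$$C_j\sum_xd_x\,\frac{\Lambda(x)^{j+1}}{|V(x)|}\,\Big|\frac{\wt G}{dz}(x)\Big| .$$
This is a Riemann sum along $\gamma_i$, and it gives the second sum in $(3)$.

The old slot $T_i(\B_{10R})$ becomes a disc with $\gamma_i$ in its frame. Its children are $T_i(\B_{R_0})$ and the discs of radius $2\rho_x$ about the points $x$. Since $\rho_x\le2C_*\theta_0d_x$, Definition \ref{dtree} is satisfied if $\theta_0$ is small.

\smallskip
\noindent{\bf Case 3: an outer zero $y$.} Let $k$ be its multiplicity. Since $|U(y)|>1$, on $B(y,N^{-2})$ we have
$$|\wt P(z)|=(c_y+o(1))\,|z-y|^k\,|U(y)|^N,\qquad c_y>0,$$
while $|\wt P|\to\infty$ uniformly on the rest of a fixed neighborhood of $y$. So there is a round hole at $y$, with radius tending to $0$, outside which $|\wt P|\ge\Lambda$ near $y$, and on whose boundary $|\wt P|\le3\Lambda$. As $\wt G$ is holomorphic at $y$, its contribution to $(3)$ tends to $0$.

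For each circle $\{|z|=r\}$ of outer zeros, in increasing order, we add a new root $\B_{2r}$ with this circle in its frame. Its children are the previous root and small discs around the new holes.
\end{proof}

Together, the two lemmas lower the order of the pole by one power of a polynomial. We iterate this first for a single polynomial.

\begin{lemma}\label{lone}
Let $G$ be a differential, let $Q$ be a non-constant polynomial, and let $j\ge0$. For all large $R_0$ and all $\eps>0$, there is an extension $(\wt G;\wt Q)$ at radius $R_0$, with error $\eps$, such that $\wt G$ is holomorphic at $\infty$ and
\begin{equation}\label{wmass}
\sum_H\max\Big(1,\sup_{\partial H}|\wt Q|^{-1}\Big)^j\int_{\partial H}|\wt G|\ \le\ C_j\max_{0\le l\le j}\big|\res_\infty(G/Q^l)\big|+\eps .
\end{equation}
\end{lemma}

\begin{proof}
We call the left side of \eqref{wmass} the weighted mass. Choose $J\ge j$ such that $G/Q^{J+1}$ is holomorphic at $\infty$. We shall compose $J+1$ extensions, indexed by $k=J,J-1,\dots,0$. Let $\eps'>0$ be small.

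Before step $k$ we have a pair $(G_*;Q_*)$ such that $G_*/Q_*^{k+1}$ is holomorphic at $\infty$. We extend it at a radius $R_*$ beyond which $|Q_*|\ge1/\theta_0$. In the first step $R_*=R_0$, and afterwards $R_*$ is the radius of the current root, enlarged if necessary. Let $t\ge1$ be a parameter. Choose $R\ge10R_*$ so large that $\int_{|z|=R}|G_*/Q_*^{k+1}|$ is as small as we need.

Apply Lemma \ref{lS} to $G_*/Q_*^k$ at radius $10R$, with very small error, obtaining $G'$. Then apply Lemma \ref{lW} with polynomial $Q_*$, exponent $k$, and $\Lambda\equiv1/t$, obtaining $Q'$. The pair $(G'Q'^k;Q')$ is an extension of $(G_*;Q_*)$ at radius $R_*$, with error as small as we please. Its differential, divided by $Q'^k$, is holomorphic at $\infty$, so the next step can be performed. Since $\sum w_i=1$, the second sum in Lemma \ref{lW} $(3)$ is as close as we please to
$$t^{-k-1}\int_{|z|=R}|G_*/Q_*^{k+1}|,$$
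which is negligible. Also $|Q'|^{-1}\le t$ on the body. Hence this step has weighted mass at most
\begin{equation}\label{step}
2\pi\,8^k\,t^{\,j-k}\,\big|\res_\infty(G_*/Q_*^k)\big|+\eps' .
\end{equation}

If $k>j$, we choose $t$ so large that \eqref{step} is at most $2\eps'$. If $k\le j$, we take $t=1$. Let $m_*:=\max_{l\le j}|\res_\infty(G_*/Q_*^l)|$. By \eqref{eres}, each step increases $m_*$ by at most its weighted mass plus $\eps'$. Thus each step with $k>j$ contributes $O(\eps')$ both to $m_*$ and to the weighted mass. Each of the $j+1$ remaining steps contributes at most $C_jm_*+O(\eps')$. In view of Remark \ref{rcomp}, we obtain \eqref{wmass} by taking $\eps'$ small, depending on $J$, $j$ and $\eps$. After the step $k=0$, the differential is holomorphic at $\infty$.
\end{proof}

It matters that the constant in \eqref{wmass} does not depend on $J$. In the next proof, we have no control of $J$.

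\begin{proof}[Proof of Proposition \ref{pmain}]
Choose $j_0$ such that $\omega/P^{j_0+1}$ is holomorphic at $\infty$. We compose $j_0+1$ extensions, indexed by $j=j_0,\dots,0$. Let $\eps'>0$ be small.

Before step $j$ we have data $(\omega_*;P_*,Q_*)$ such that $\omega_*/P_*^{j+1}$ is holomorphic at $\infty$. Define $X_*,Y_*$ accordingly, and set
$$m_*:=\max_{a+b\le j_0}\big|\res_\infty(X_*^aY_*^b\,\omega_*)\big| .$$
Initially $m_*=0$, by \eqref{mom}. As before, we extend at a radius $R_*$, which is $R_0$ or the radius of the enlarged root, beyond which $|P_*|\ge10/\theta_0$ and $|Q_*|\ge2$. Choose $R\ge10R_*$ large, so that in particular $\int_{|z|=R}|\omega_*/P_*^{j+1}|$ is negligible.

Apply Lemma \ref{lone} to $G:=\omega_*/P_*^j$ and $Q_*$, at radius $10R$ and with very small error, obtaining $(G';Q')$. For $0\le l\le j$ we have
$$G/Q_*^l=X_*^{j-l}Y_*^l\,\omega_*,$$
so the weighted mass \eqref{wmass} is at most $C_jm_*+\eps'$.

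Now apply Lemma \ref{lW} with polynomial $P_*$, exponent $j$, and
$$\Lambda:=10\max(1,|Q'|^{-1}).$$
This function is bounded and continuous on $\mathcal O$. It equals $10$ on the annuli, so \eqref{hyp} holds. Let $P'$ be the resulting polynomial. Then $(G'P'^j;P',Q')$ is an extension of $(\omega_*;P_*,Q_*)$ at radius $R_*$, with error as small as we please. Its differential, divided by $P'^j$, is holomorphic at $\infty$. On its body $|P'|\ge\Lambda$, that is,
\begin{equation}\label{small}
|1/P'|\le1/10,\qquad|1/(P'Q')|\le1/10 .
\end{equation}
In Lemma \ref{lW} $(3)$, the first sum is at most $80^j$ times the weighted mass, and the second is negligible by the choice of $R$. So this step has mass at most $C_j(m_*+\eps')$. By \eqref{eres} and \eqref{small}, it increases $m_*$ by at most the same amount plus $\eps'$.

Since $m_*=0$ at the start, the total mass after $j_0+1$ steps is at most $C_{j_0}\eps'$. The differential is then holomorphic at $\infty$. If the successive errors are small enough, \eqref{small} persists on the body of the composite extension, with $1/8$ in place of $1/10$.
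\end{proof}

\section{$\eps$-approximability and corona solutions: proof of Theorem \ref{t2}}

Let $E:=\partial\Omega$. We use the theorem of \cite{HMM} in the following form: \emph{if $E$ is UR, then every function harmonic and bounded by $1$ off $E$ is $\eps$-approximable, with a Carleson constant depending only on $\eps$ and the UR constants.} The planar case is recorded in \cite[Theorem 1.1]{GMT}.

Suppose that $\gamma\le\max_j|f_j|\le1$ in $\Omega$, and extend the $f_j$ by zero to the other components of $\C\setminus E$. Let $\vp_j$ be an $\eps$-approximant of $f_j$, with $\eps\ll\gamma^2/m$. We average $\vp_j$ over balls of radius comparable to $\eps\delta$, and join the averages by a partition of unity. By Poincar\'e's inequality, this preserves the Carleson condition. So, at the cost of a constant factor in $\eps$, we may assume that $\vp_j$ is smooth and that $|\nabla\vp_j|\lesssim1/\delta$. We may also take $\vp_j=f_j(\infty)$ where $\delta\ge C_\eps\diam E$. Put
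$$\psi_j:=\overline{\vp_j}\Big/\sum_i\overline{\vp_i}\,f_i .$$
Then $\psi_j$ is bounded, $\sum f_j\psi_j=1$, and $|\dbar\psi_j|\lesssim\sum_i|\nabla\vp_i|$.

For small $\tau>0$, let $K_\tau:=\{z\in\Omega:\delta(z)\ge\tau\}$, with $\infty$ included.

\begin{lemma}\label{ldbar}
Let $\theta$ be a smooth function in $\Omega$, vanishing where $\delta\ge C\diam E$, such that $|\theta|\lesssim1/\delta$ and $|\theta|\,dA$ is a Carleson measure. Then there is $u\in C(K_\tau)$, with $\dbar u=\theta$ in the interior, which is bounded on $\partial K_\tau$ by a constant independent of $\tau$.
\end{lemma}

We grant the lemma for a moment, and solve $\dbar u_{ij}=\psi_i\dbar\psi_j$. The functions
$$g_j:=\psi_j+\sum_i(u_{ji}-u_{ij})f_i$$
are holomorphic in the interior of $K_\tau$ and satisfy $\sum f_jg_j=1$. By the maximum principle, they are bounded on $K_\tau$ independently of $\tau$. Letting $\tau\to0$ and using normal families, we obtain Theorem \ref{t2}.

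\begin{proof}[Proof of Lemma \ref{ldbar}]
Let $u_0$ be the Cauchy transform of $\theta1_{K_\tau}$. By the Hahn--Banach theorem, the distance in $C(\partial K_\tau)$ from $u_0$ to the functions holomorphic near $K_\tau$ is the supremum of $|\int u_0\,d\lambda|$ over the measures $\lambda$ on $\partial K_\tau$, with $\|\lambda\|\le1$, which annihilate those functions. For such $\lambda$, the function
$$F(\zeta):=\int\frac{d\lambda(z)}{z-\zeta}$$
vanishes off $K_\tau$. By Fubini's theorem, it suffices to prove that $\iint_{K_\tau}|\theta F|\,dA\lesssim1$.

Let $\{x_l\}$ be a maximal $\tau$-separated subset of $E$, let $B_l:=B(x_l,10\tau)$, and put
$$M_l:=\int\frac{\tau\,d|\lambda|(z)}{(\tau+|z-x_l|)^2}.$$
The ADR property gives $\sum_l\tau M_l\lesssim1$. Since $F(x_l)=0$, and $\delta=\tau$ on the support of $\lambda$, for $\zeta\in B_l$ we have
$$|F(\zeta)|=|F(\zeta)-F(x_l)|\lesssim M_l+\int_{2B_l}\frac{d|\lambda|(z)}{|z-\zeta|}.$$
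Hence $\iint_{B_l}|F|\,dA\lesssim\tau^2M_l$. So the region $\{\tau\le\delta\le4\tau\}$ contributes at most $C\sum\tau M_l\lesssim1$. We also see that $|F|\lesssim M_l$ on $B_l\cap\{\delta=4\tau\}$.

Choose continuous functions $0\le\phi_l\le1$ on $E$, equal to $1$ on $2B_l$ and supported in $4B_l$. Let $\phi:=\sum M_l^{1/p}\phi_l$, so that $\|\phi\|_p^p\lesssim\sum\tau M_l\lesssim1$. Since $E$ is ADR, the harmonic measure of $E\cap2B_l$ is bounded below in $B_l\cap\Omega$. Thus $|F|^{1/p}\lesssim u_\phi$ on $\Omega\cap\{\delta=4\tau\}$. As $|F|^{1/p}$ is subharmonic, the same bound holds on $K_{4\tau}$. By Carleson's lemma and $(D_p)$,
$$\iint_{K_{4\tau}}|\theta F|\,dA\lesssim\iint_\Omega u_\phi^{\,p}\,|\theta|\,dA\lesssim\int_E(Nu_\phi)^p\,d\sigma\lesssim1 .\qedhere$$
\end{proof}

\begin{remark}
Uniform rectifiability was used only to obtain the approximants. Lemma \ref{ldbar} relies on the ADR property and $(D_p)$ alone. In the domain of Theorem \ref{t1}, the approximants still exist off $\Gamma$, so they cannot by themselves produce corona solutions.
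\end{remark}

\appendix

\section{Trees of discs span ADR sets}\label{app}

\begin{proof}[Proof of Lemma \ref{ltree}]
Let $\Gamma$ be the union, over all discs $D$ of the tree, of $L_D$ minus the interiors of the children of $D$. Then $\Gamma$ is compact, and it contains each circle $\partial D$ and the boundary of each hole. Each frame is connected and meets every child. It therefore stays connected when its part inside a child is replaced by the boundary circle of that child. Proceeding down the tree, we see that $\Gamma$ is connected.

There is an absolute constant $C_0$ such that every frame satisfies $H^1(L_D\cap B(x,r))\le C_0r$ and $H^1(L_D)\le C_0r(D)$. By property $(b)$ of Definition \ref{dtree} and a geometric series,
\begin{equation}\label{pack}
H^1(\Gamma\cap D)\le2C_0\,r(D)\qquad\text{for every disc $D$ of the tree.}
\end{equation}

Fix a ball $B=B(x,r)$ meeting $\Gamma$. If the root has radius less than $2r$, then \eqref{reg} follows from \eqref{pack}. Otherwise, let $D$ be a minimal disc of the tree which meets $B$ and has $r(D)\ge2r$. Then $B\subset2D$. By $(a)$, the set $(\Gamma\cap B)\setminus D$ lies in the frame of the parent of $D$, and is empty if $D$ is the root. The set $\Gamma\cap B\cap D$ is covered by $L_D\cap B$ and by the children $D'$ of $D$ that meet $B$.

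These children have $r(D')<2r$, so the disjoint discs $2D'$ lie in $B(x,7r)$. The connected set $L_D$ meets $D'$ and contains $\partial D$, so $H^1(L_D\cap2D')\ge r(D')$. Hence $\sum r(D')\le7C_0r$. By \eqref{pack}, we conclude that
$$H^1(\Gamma\cap B)\le2C_0r+14C_0^2\,r .\qedhere$$
\end{proof}

\end{document}
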